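\documentclass{article}
\usepackage[height=9in,width=6.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\epsilon}
\newcommand{\dv}{\mathfrak D}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Finite-Gap Asymptotics of the Intermediate Long Wave Equation\\ in the Small-Dispersion Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the dispersive shock waves of the intermediate long wave (ILW) equation. The initial condition is any bounded, square-integrable $C^4$ function, of any sign and with any number of lobes, and its scattering data are not modified. We prove that at every time, and near almost every point, the small-dispersion solution is asymptotic to a theta-function solution of finite genus, up to a phase shift. The convergence is strong in $L^2$. The spectrum of this solution is determined from the initial condition by an obstacle problem, and it obeys the Whitham equations.
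\end{abstract}

\section{Introduction}

Long internal waves in a stratified fluid of depth $\delta>0$ are modeled by the intermediate long wave (ILW) equation
\begin{equation}\label{ILW}
u_t+2uu_x+\e\,\mathcal T_{\delta\e}[u_{xx}]=0,
\end{equation}
where $\mathcal T_{\delta\e}$ has Fourier multiplier $i(\coth(\delta\e\xi)-1/\delta\e\xi)$. For small $\e$, a solution follows the inviscid Burgers equation until the gradient catastrophe. It then develops oscillations of wavelength $O(\e)$, called a dispersive shock wave (DSW). Whitham's theory predicts that a DSW is locally a multi-phase wave with slowly varying parameters. For the ILW equation, these waves and their formal modulation equations were described by I.~M.~Krichever \cite{Kr91}.

For the Korteweg--de Vries (KdV) equation, the corresponding theory is due to H.~Flaschka, M.~G.~Forest and D.~W.~McLaughlin \cite{FFM}. P.~D.~Lax and C.~D.~Levermore \cite{LL} found the weak limit, and the oscillations were resolved in \cite{Ve,DVZ}, in each case using WKB scattering data. J.~Quastel and C.~A.~Rodriguez \cite{QR} recently obtained the weak limit for all $L^2$ data by a method that does not determine the waveform. For the Benjamin--Ono equation, an explicit solution formula gives the weak limit and, for rational data, strong asymptotics; see \cite{GGM}.

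Less is known for \eqref{ILW}. The direct scattering theory of \cite{KAS} was made rigorous by P.~Perry and Y.~Wu \cite{PW}, mostly for small potentials, whereas the potentials here are large. M.~D.~Mitchell \cite{Mi} replaced a positive single-lobed initial condition by a soliton ensemble, expressed its weak limit through an equilibrium problem, and proved $L^2$ convergence to the Burgers solution before the catastrophe. That work leaves open the passage to true initial conditions and the description of the DSW. We address both.

\subsection{The Scattering Equation}

Replacing $u,t,\e$ by $2\delta u,\ t/2\delta,\ 2\delta\e$, we may take $\delta=1/2$. Then $v(X,T)=u(\e X,\e T)$ solves
\begin{equation}\label{micro}
v_T=(Mv-v^2)_X,\qquad M=D\coth(D/2)-2,\qquad D=-i\partial_X .
\end{equation}
The scattering equation, for $\psi$ holomorphic in the strip $-1<\im X<0$, is
\begin{equation}\label{scat}
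L\psi:=\psi(X-i)+i\psi'(X)-(1+v(X))\psi(X)=z\psi(X).
\end{equation}
Thus $L=L_0(D)-v$ with $L_0(\xi)=e^\xi-1-\xi$. Up to complex conjugation, this is the self-adjoint Lax operator used in \cite{HKV}.

We always write $z=E+i\eta$, and we set $\Pi=\{\eta>-\pi\}$. The map $k\mapsto z=k-\log(1+k)$ takes the upper half-plane conformally onto $\Pi\setminus[0,\infty)$. Let $k(z)$ be its inverse. In the variable $\zeta=1+k$, the negative $z$-axis is the upper half of the quadratrix of \cite{Mi}. Near $0$, $k\sim\sqrt{2z}$ is analytic in $\sqrt z$. The function $\gamma=\im k$ is continuous on $\overline\Pi$, vanishes on $\partial\Pi\cup[0,\infty)$, and satisfies $\eta_+\le\gamma\le\pi+\eta$.

A \emph{sector} is a set $\{\eta\ge c|z|,\ |z|\ge R\}$ with $c>0$ arbitrary and $R=R(c)$ large. The even part of a function on $|\eta|<\pi$ is $f^{\rm e}(z)=\frac12(f(z)+f(\bar z))$.

\subsection{Finite-Gap Solutions of the ILW Equation}

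A \emph{finite-gap set} is $\Sigma=[\lambda_0,\lambda_1]\cup\dots\cup[\lambda_{2g},\infty)$, with $g\ge0$ and $\lambda_0<\dots<\lambda_{2g}$. The Schottky double $\mathcal S$ of $\Pi\setminus\Sigma$ is a compact Riemann surface of genus $g$ with an involution $P\mapsto\bar P$. It has one real oval for each bounded band, and an outer oval. The outer oval contains two points with $z=\infty$: the point $P_\infty$ with local parameter $1/k$, and the point $P_0$ with local parameter $1+k$.

Let $\im p$ and $\im q$ be the harmonic functions on $\Pi\setminus\Sigma$ that vanish on $\Sigma\cup\partial\Pi$ and differ from $\im k$ and $\im k^2$ by bounded functions. By reflection, the multivalued holomorphic functions $p,q$ can be normalized so that at $P_\infty$
\begin{equation}\label{pq}
p=k+\frac{m_1}{k}-\frac{m_2}{2k^2}+O(k^{-3}),\qquad q=k^2+O(k^{-1}).
\end{equation}
Let $\omega_j$ be the harmonic measure of the $j$th bounded band. Integrating clockwise around that band, define
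\[
U_j=\frac1{2\pi}\oint dp,\qquad W_j=\frac1{2\pi}\oint dq,\qquad B_{jl}=\frac12\iint_{\Pi\setminus\Sigma}\nabla\omega_j\cdot\nabla\omega_l ,
\]
\begin{equation}\label{wave}
\vartheta(Z)=\sum_{n\in\Z^g}e^{2\pi i\,n\cdot Z-\pi\, n\cdot Bn},\qquad
\U_\Sigma(Z)=m_1+2\im\,(U\cdot\nabla\log\vartheta)(Z+\tfrac i2U),\quad Z\in\R^g .
\end{equation}
Lemma \ref{theta} shows that $\U_\Sigma(Z+XU+TW)$ is a smooth solution of \eqref{micro} with mean $m_1$ and mean square $m_2$. For $g=0$ it is the constant $-\lambda_0$, and for $g=1$ it is a periodic traveling wave.

\subsection{Results and Outline}

\begin{definition}[Admissible family]\label{adm}
Let $u_0\in C^4(\R)\cap L^2(\R)\cap L^\infty(\R)$ be real. Real solutions $u^\e$ of \eqref{ILW} form an admissible family if $u^\e(\cdot,0)\to u_0$ in $L^2(\R)$ as $\e\to0^+$.
\end{definition}

The main example is $u^\e(\cdot,0)=u_0$. By the main theorem of \cite{Mi}, the soliton ensembles there are another example when $u_0\in C^4$. The initial condition enters our results through the WKB exponent
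\[
h_0(y;z)=-\int_0^y\gamma(z+u_0(s))\,ds .
\]

\begin{theorem}[The modulated spectrum]\label{spec}
Let $u_0$ be as in Definition \ref{adm}.
\begin{enumerate}
\item[(a)] For each $(x,t)\in\R^2$ there is a unique continuous function $h=h(x,t;\cdot)$ on $\overline\Pi$ with the following properties. It is harmonic on $\Pi\setminus\R$, vanishes on $\partial\Pi$, and grows at most polynomially. The function $h+\im(xk+tk^2)$ is bounded in sectors. For every $y$, the function $h-h_0(y;\cdot)$ is subharmonic where it is positive and superharmonic where it is negative.
\item[(b)] For each $E\in\R$ there is a unique $Y=Y(x,t,E)$ such that $(h-h_0(Y;\cdot))^{\rm e}(E+i\eta)=o(\eta)$ as $\eta\to0$. The function $Y$ is continuous.
\item[(c)] For every $t$ and almost every $x$, the equation $E+u_0(Y(x,t,E))=0$ has finitely many roots. Hence
\[
\Sigma(x,t):=\overline{\{E:\ E+u_0(Y(x,t,E))>0\}}
\]
is a finite-gap set.
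\item[(d)] The functions $p,q$ of $\Sigma(x,t)$ satisfy $h_x=-\im p$ and $h_t=-\im q$ almost everywhere. In particular, the Whitham equations $\partial_t\,dp=\partial_x\,dq$ hold in distributions at each fixed $z\in\Pi\setminus\R$.
\end{enumerate}
\end{theorem}

At $t=0$ we have $Y=x$ and $\Sigma=[-u_0(x),\infty)$. The equation in (c) takes over the role of the method of characteristics. Our main result is the following.

\begin{theorem}[Finite-gap asymptotics]\label{main}
For every admissible family, every $t\in\R$ and every $\ell>0$,
\begin{equation}\label{mainlim}
\lim_{\e\to0^+}\int_\R\ \inf_{Z\in\R^{g}}\iint_{[-\ell,\ell]^2}\big|u^\e(x+\e X,t+\e T)-\U_{\Sigma(x,t)}(Z+XU+TW)\big|^2\,dX\,dT\ dx=0,
\end{equation}
where $g,U,W$ are those of $\Sigma(x,t)$.
\end{theorem}

The phase $Z$ is not identified. It cannot be under Definition \ref{adm}, which allows the data to be translated by $O(\e)$.

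Section \ref{sec2} develops a Weyl theory for \eqref{scat} whose basic bounds do not depend on $v$. Section \ref{sec3} proves Theorem \ref{spec}, with $h$ arising as the growth exponent of the Weyl solution. Section \ref{sec4} shows that local limits of $u^\e$ are reflectionless, classifies them, and proves Theorem \ref{main}.

Several ideas come from earlier work. The difference of resolvents in Lemma \ref{dim} was computed for $v=0$ by R.~Killip, M.~Vi\c san and Y.~Wu \cite{KVW}. Identity \eqref{green} is a relative of T.~Kato's rank-one commutator \cite{Ka}. The condition in (a) generalizes the variational conditions of \cite{LL,Mi}, and we derive it from the subharmonicity of transfer matrices, as used in \cite{CS}. The proof of (c) uses the squaring device of \cite{DKM} and the Sard-type argument of \cite{FR}. Inequality \eqref{kotani} is modeled on S.~Kotani's theory \cite{Ko}.

Equation \eqref{ILW} is globally well-posed in $L^2$ and preserves $H^\infty$ and the $L^2$ norm \cite{ABFS,IS}. Approximating each $u^\e$ to within $\e$ in $C([-1/\e,1/\e];L^2)$, we assume from now on that $u^\e(\cdot,0)\in H^\infty$.

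\section{Weyl Theory for the ILW Scattering Equation}\label{sec2}

In this section $v$ is real and bounded with all its derivatives, and constants do not depend on $v$. We write
\[
f^\circ(X)=f(X-i/2),\qquad V(a)^2=\int_\R\frac{v(X)^2\,dX}{1+(X-a)^2}.
\]

\subsection{Right and Left Solutions}

Let $\mathcal D\subset L^2$ be the domain of $L_0(D)$, and let $R(z)=(L-z)^{-1}$. We have $e^{\pm\pi X}Le^{\mp\pi X}=L'\mp i\pi$, where $L'=-e^D-D-1-v$ is self-adjoint on $\mathcal D$. So $L-z$ is inverted on $e^{\mp\pi X}L^2$ by
\[
K_\pm(z)=e^{\mp\pi X}(L'-z\mp i\pi)^{-1}e^{\pm\pi X},\qquad \pm\eta>-\pi .
\]
Let $\mathcal X=e^{-\pi X}\mathcal D+e^{\pi X}\mathcal D$. Splitting with an error function shows that $\mathcal D\subset\mathcal X$. By a \emph{solution} we mean a solution of \eqref{scat} in $\mathcal X$. It is a \emph{right solution} if it lies in $\mathcal D+e^{-\pi X}\mathcal D$, and a \emph{left solution} if it lies in $\mathcal D+e^{\pi X}\mathcal D$.

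\begin{lemma}\label{dim}
For $z\in\Pi\setminus\R$, the right solutions form a line, equal to the range of $R-K_+$. The left solutions at $\bar z$ also form a line. For $|\eta|<\pi$, the solutions form a plane, equal to the range of $K_--K_+$. On functions with Gaussian decay, $K_+(z)=e^{-2\pi X}R(z+2\pi i)e^{2\pi X}$.
\end{lemma}

\begin{proof}
The operator $L-z$ maps $\mathcal D+e^{-\pi X}\mathcal D$ onto $L^2+e^{-\pi X}L^2$. If $f_1+f_2$ is in its kernel, then $f_1+f_2=(R-K_+)f$ with $f=(L-z)f_1$. A surjection is semi-Fredholm, so the dimension of the kernel is constant along the homotopy $sv$, $0\le s\le1$. For $v=0$, the convolution kernel of $R-K_+$ is $i$ times the sum of the residues of $e^{i\xi X}/(L_0(\xi)-z)$ in $0<\im\xi<\pi$. There is one pole, $\xi=\log(1+k)$, and it is simple. This gives the first claim, and the second follows from the symmetry $f\mapsto\overline{f(-X)}$.

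The same argument applies to $\mathcal X$, since there are two poles in $|\im\xi|<\pi$. It also applies to $e^{-\pi X}\mathcal D+e^{-2\pi X}\mathcal D$. There the kernel is trivial, because $\im L_0\le-\pi$ for $\pi\le\im\xi\le2\pi$. As $e^{2\pi X}Le^{-2\pi X}=L-2\pi i$, this gives the last claim.
\end{proof}

To replace the Wronskian, define
\[
F_a(X)=\frac1{1+e^{-2\pi(X-a)}},\qquad \langle f,g\rangle_a=\int F_a'f\bar g\,dX,\qquad [f,g]_a=f^\circ(a)\overline{g^\circ(a)}-\langle f,g\rangle_a ,
\]
and let $\|\cdot\|_a$ be the norm of $\langle\cdot,\cdot\rangle_a$. Note that $F_a'=2\pi F_a(1-F_a)$. The function $F_a$ has period $i$ and residue $1/2\pi$ at $a+i/2$. Move the integral of $F_a(X)f(X-i)\overline{g(\bar X)}$ from $\R$ to $\R+i$, and integrate the derivative term of $L$ by parts. The result is
\begin{equation}\label{green}
\int F_a\,(\bar g\,Lf-f\,\overline{Lg})\,dX=i[f,g]_a .
\end{equation}
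With $1-F_a$ in place of $F_a$, the right side changes sign. These identities hold for $f,g\in\mathcal X$ whenever the weight absorbs their exponential factors. The weight $F_a-F_b$ always does, so for all $f,g\in\mathcal X$,
\begin{equation}\label{green2}
\langle Lf,g\rangle_a-\langle f,Lg\rangle_a=-i\,\partial_a[f,g]_a .
\end{equation}

For $z\in\Pi\setminus\R$, let $\psi\ne0$ be a right solution at $z$ and let $\chi\neq0$ be a left solution at $\bar z$. Put
\[
I(a)=\int F_a|\psi|^2,\qquad J(a)=\int(1-F_a)|\chi|^2 .
\]
Then $0\le-I'=\|\psi\|_a^2\le2\pi I$ and $0\le J'=\|\chi\|_a^2\le2\pi J$. By \eqref{green},
\begin{equation}\label{flux}
|\psi^\circ|^2=-I'+2\eta I,\qquad |\chi^\circ|^2=J'+2\eta J .
\end{equation}
For $\eta>0$ it follows that $\psi^\circ$ and $\chi^\circ$ have no real zeros. Since $|F_a''|\le2\pi F_a'$, the functions $\log|\psi^\circ|$ and $\log|\chi^\circ|$ then have Lipschitz constant $\pi$.

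\begin{lemma}\label{weyl}
The number $[\psi,\chi]_a$ is nonzero and independent of $a$. We normalize it to be $1$. Then
\begin{equation}\label{rank}
(R-K_+)f=i\psi\int f\bar\chi,\qquad \frac1{3\pi+2\eta}\le\sqrt{I(a)J(a)}\le\frac1{|\eta|}+\frac1{\pi+\eta}.
\end{equation}
\end{lemma}

\begin{proof}
Constancy follows from \eqref{green2}. For $f\in C_c^\infty$, \eqref{green} gives $\int F_af\bar\chi=i[K_+f,\chi]_a$ and $\int(1-F_a)f\bar\chi=-i[Rf,\chi]_a$. Adding these proves the nonvanishing and the formula. Hence $\sqrt{IJ}$ is the operator norm of $\sqrt{F_a}\,(R-K_+)\sqrt{1-F_a}$. The upper bound follows from $\sqrt{F_a}\le\min(1,e^{\pi(X-a)})$ and $\sqrt{1-F_a}\le\min(1,e^{-\pi(X-a)})$. The lower bound follows from $|\psi^\circ\chi^\circ|\le2(\pi+\eta)\sqrt{IJ}$ and $|\langle\psi,\chi\rangle_a|\le\pi\sqrt{IJ}$.
\end{proof}

Let $\kappa(s)=e^{-(s-c)^2}/(2\pi i(s-c))$ with $c=a-i/2$. For any solution $f$, Cauchy's formula and \eqref{scat} give
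\begin{equation}\label{eval}
f^\circ(a)=\int f(s)\big[(i\partial_s+1+v+z)\kappa(s-i)-\kappa(s)\big]\,ds .
\end{equation}
Therefore
\begin{equation}\label{point}
|f^\circ(a)|+|f^{\circ\prime}(a)|\le C(1+|z|+V(a))\,\|f\|_a .
\end{equation}

\begin{lemma}\label{large}
Let $\Phi(X)=e^{izX}\psi^\circ(X)$. In each sector, $|\Phi'(a)/\Phi(a)-ik|\le CV(a)/|z|$.
\end{lemma}

\begin{proof}
Put $\zeta=1+k$ and $s=\xi-\log\zeta$, and consider the multiplier
\[
m(\xi)=\frac{s\,e^{\xi/2}}{L_0(\xi)-z}=\frac{\zeta^{-1/2}e^{s/2}}{(e^s-1)/s-1/\zeta},\qquad -\frac\pi2\le\im\xi\le\frac{3\pi}2 .
\]
The last denominator has modulus at least $c|(e^s-1)/s|$. Indeed, when $\re s$ is very negative, $(e^s-1)/s$ has argument near $0$ and $1/\zeta$ does not, and elsewhere $1/\zeta$ is negligible. So $|m|\le C|z|^{-1/2}(1+|s|)e^{-|\re s|/2}$. Shifting contours, the convolution kernel of $m(D)$ is bounded by $C|z|^{-1/2}\min(e^{-3\pi X/2},e^{\pi X/2})$. Since $(D-\log\zeta)\psi^\circ=m(D)(v\psi)$, Cauchy--Schwarz gives
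\[
|(D-\log\zeta)\psi^\circ(a)|\le C|z|^{-1/2}V(a)\sqrt{I(a)} .
\]
Now use $|\psi^\circ|^2\ge2\eta I$ and $z+\log\zeta=k$.
\end{proof}

\subsection{Time Evolution}

Let $v$ be an $H^\infty$ solution of \eqref{micro}, and let $Q=2D(e^D-1)^{-1}v$. This function is holomorphic in the strip and bounded there with all its derivatives. It satisfies $Q=(M+2)v+iv'$ and $Q(X)-Q(X-i)=2iv'$, and $Q^\circ$ is real. A family of solutions $f(T)$ at $z$ is \emph{transported} if
\[
\mathcal Bf:=f_T+i(\partial_X+iz)^2f+iQf=0 .
\]
If $\psi$ is transported, then $i\Phi_T=\Phi''+Q^\circ\Phi$. This is the second half of the Lax pair of \cite{KAS}.

\begin{lemma}\label{transport}
Each of the spaces in Lemma \ref{dim} is carried from time $0$ to time $T$ by a unique transport map, which is holomorphic in the spectral parameter. If $f,g$ are transported solutions at $z,z'$, and $\mu=z-\bar z'$, then
\begin{equation}\label{cons}
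\partial_T[f,g]_a=i\mu\,j(f^\circ,g^\circ)(a),\qquad j(f,g):=(z+\bar z')f\bar g-i(f'\bar g-f\bar g').
\end{equation}
In particular $[\psi,\chi]$ is conserved, and $I_T=-j(\psi^\circ,\psi^\circ)$.
\end{lemma}

\begin{proof}
Let $\mathcal B^-$ be $\mathcal B$ with $Q(X-i)$ in place of $Q$. A direct computation gives
\begin{equation}\label{lax}
(L-z)\mathcal B-\mathcal B^-(L-z)=v_T-(Mv-v^2)_X=0 .
\end{equation}
Applying the differences of resolvents in Lemma \ref{dim} to fixed test functions gives local frames for the solution spaces. The frames are smooth in $T$ and holomorphic in $z$, and their $X$-derivatives lie in the same weighted spaces. By \eqref{lax}, $\mathcal B$ maps smooth families of solutions to solutions of the same type. In a frame, $\mathcal Bf=0$ is therefore a finite linear system of ordinary differential equations. This proves the first claim.

Write $j=j(f,g)$ and $j^\circ=j(f^\circ,g^\circ)$. Since $\im Q=v'$ and $Q^\circ$ is real,
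\[
(f\bar g)_T=(\partial_X+i\mu)j+2v'f\bar g,\qquad (f^\circ\overline{g^\circ})_T=(\partial_X+i\mu)j^\circ .
\]
Apply \eqref{green2} to the pairs $(f,g)$, $(f',g)$ and $(f,g')$, using $Lf'=zf'+v'f$. Combining the results as in the definition of $j$ gives $\int F_a'(i\mu j+2v'f\bar g)=\partial_a(j^\circ(a)-\int F_a'j)$. Hence $\partial_T\langle f,g\rangle_a=\partial_aj^\circ(a)$, and \eqref{cons} follows.
\end{proof}

\subsection{The Kernel on the Center Line}

Define
\[
\Gamma(X,X';z)=e^{iz(X-X')}\psi^\circ(X)\overline{\chi^\circ(X')},\qquad \Gamma^*(X,X';z)=\overline{\Gamma(X',X;z)} .
\]
By \eqref{flux}, \eqref{rank} and Lemma \ref{large},
\begin{equation}\label{Gbound}
|e^{-iz(X-X')}\Gamma|\le e^{\pi|X-X'|}\Big(4+\frac{2\pi}{|\eta|}\Big),\qquad
e^{-ik(X-X')}\Gamma=1+O(1/|z|)\ \text{ in sectors}.
\end{equation}
The implied constant depends only on the sector and on bounds for $X$, $X'$ and $V(0)$.

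\begin{lemma}\label{kernel}
The kernel $\Gamma$ extends holomorphically to $\{\eta>-2\pi\}\setminus\R$. Locally in $(X,X',z)$, it and its derivatives in $X,X'$ are $O((1+V(0))^2/|\eta|)$. On $\partial\Pi$ we have $\Gamma=\Gamma^*$. The distributional jump $\Gamma(E+i0)-\Gamma(E-i0)$ is a measure with values in positive semidefinite kernels.
\end{lemma}

\begin{proof}
Use \eqref{eval} with $a=X$ and with $e^{iz(s-c)}\kappa(s)$ in place of $\kappa$. This gives $\Phi(X)=\int\psi\,e_{X,z}$, where
\[
e_{X,z}(s)=e^{izs}\big[e^{z/2}(i\partial_s+1+v)\kappa(s-i)-e^{-z/2}\kappa(s)\big],\qquad e_{X,z+2\pi i}=-e^{-2\pi s}e_{X,z}.
\]
Let $G(X,X';z)=\int e_{X,z}\,R(z)\overline{e_{X',\bar z}}$. It is holomorphic off $\R$, and $G^*(z)=G(\bar z)$. By Lemmas \ref{dim} and \ref{weyl},
\[
i\Gamma(z)=G(z)-G(z+2\pi i).
\]
This gives the first three claims. By the spectral theorem, the jump at $E$ is $2\pi$ times the matrix of spectral measures of the vectors $\overline{e_{X,E}}$, which is positive semidefinite.
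\end{proof}

\begin{lemma}\label{defect}
For $\eta>0$, let $d(a)=\Gamma(a,a;z)$ and $N(a)=1+\frac1{4\eta}\partial_a\log(J/I)$. Then $\frac12\le\re d\le|d|\le N$. For bounded $X,X',z$, with $d,N,V$ evaluated at $0$,
\begin{equation}\label{kotani}
|\Gamma-\Gamma^*|(X,X';z)\le C(1+V)\Big(\sqrt{N(N-\re d)}+\eta N\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $a=0$, and put $\alpha=\psi/\psi^\circ(0)$ and $\beta=\chi/\chi^\circ(0)$. By \eqref{flux}, both have $\|\cdot\|_0$-norm less than $1$, and $N$ is the average of $(1-\|\alpha\|_0^2)^{-1}$ and $(1-\|\beta\|_0^2)^{-1}$. Also $1/d=1-\langle\alpha,\beta\rangle_0$. So $\re d\ge\frac12$, and
\[
\frac1{|d|}\ge\re\frac1d=\frac{(1-\|\alpha\|_0^2)+(1-\|\beta\|_0^2)+\|\alpha-\beta\|_0^2}2\ge\frac1N+\frac{\|\alpha-\beta\|_0^2}2 .
\]
Hence $|d|\le N$, $\ |d|^2\|\alpha-\beta\|_0^2\le2(N-\re d)$, and $(\im d)^2\le2N(N-\re d)$. By \eqref{eval} at $z$ and at $\bar z$,
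\[
|\alpha^\circ(X)-\beta^\circ(X)|\le C(1+V)\|\alpha-\beta\|_0+C\eta .
\]
Insert these bounds in $\Gamma=d\,e^{iz(X-X')}\alpha^\circ(X)\overline{\beta^\circ(X')}$, using $|\alpha^\circ(X)|,|\beta^\circ(X)|\le e^{\pi|X|}$ and $N\ge1$.
\end{proof}

\section{The Modulated Spectrum}\label{sec3}

\subsection{The Limit of the Growth Exponent}

Take $v(X,T)=u^\e(\e X,\e T)$, transport $\psi$, and define
\[
h^\e(x,t;z)=\frac\e2\log\frac{I(x/\e,t/\e;z)}{I(0,0;z)}-\eta x,\qquad V^\e(x,t)=V(x/\e,t/\e).
\]
Then $\int(V^\e)^2dx=\pi\|u^\e\|_{L^2}^2$ is bounded. By \eqref{flux}, \eqref{point} and Lemma \ref{transport},
\begin{equation}\label{lip}
\eta_+\le-h^\e_x=\frac{|\psi^\circ|^2}{2I}\le\pi+\eta,\qquad |h^\e_t|\le C\sqrt{\pi+\eta}\,(1+|z|)^2(1+V^\e).
\end{equation}
Averaging the second bound over short $x$-intervals shows that $h^\e$ is equicontinuous in $(x,t)$, uniformly for bounded $z$.

On a closed disc in $\Pi\setminus\R$, choose $\psi$ holomorphic in $z$. Then $\log I$ and $\log J$ are subharmonic, and their sum is bounded by \eqref{rank}. Comparing each with its Poisson integral shows that
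\begin{equation}\label{harm}
\log I\ \text{ is within $O(1)$ of a harmonic function of $z$, uniformly in $a,T,\e$.}
\end{equation}
So along a subsequence $h^\e\to h$ locally uniformly on $\R^2\times(\Pi\setminus\R)$, where $h$ is harmonic in $z$. We may also assume $V^\e\rightharpoonup\bar V\in L^\infty_tL^2_x$. The bounds \eqref{lip} pass to $h$ and $\bar V$. In particular, $h$ vanishes on $\partial\Pi$ and grows at most polynomially.

\begin{lemma}\label{data}
We have $h(x,0;z)=h_0(x;z)$, and $|h_t+\im k^2|\le C\bar V$ in sectors. Consequently $h+\im(xk+tk^2)$ is bounded in sectors.
\end{lemma}

\begin{proof}
Along a further subsequence, for almost every $x$, the potential $u^\e(x+\e X,0)$ tends to the constant $u_0(x)$ in $L^2(dX/(1+X^2))$. Translates of a Gaussian span a core, so the resolvents of $L$ and $L'$ converge strongly. Thus $\psi=(R-K_+)f$ converges in $L^2(F_0\,dX)$ for each fixed test function $f$. Hence $-h^\e_x=\eta+\|\psi\|_0^2/2I$ tends to its value for the constant potential, which is $\gamma(z+u_0(x))$.

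For $\eta>0$, \eqref{flux} shows that $\e\log|\Phi(x/\e,t/\e)/\Phi(0,0)|=h^\e+O(\e)$. Moreover
\[
\partial_T\log|\Phi|=\partial_X\im(\Phi'/\Phi)+\im\big((\Phi'/\Phi)^2\big).
\]
The first term tends to zero as a distribution in $(x,t)$. The second is $-\im k^2+O(V^\e)$ in sectors, by Lemma \ref{large} and the bound $|\re(\Phi'/\Phi-ik)|\le2\pi$. For the last claim, average over a unit $x$-interval and use \eqref{lip}.
\end{proof}

For fixed $(x,t)$, put $w_y=(h-h_0(y;\cdot))^{\rm e}$. By \eqref{lip} and $\gamma\ge\eta_+$,
\begin{equation}\label{mono}
\partial_yw_y\ge|\eta|/2,\qquad -\partial_xw_y\ge|\eta|/2 .
\end{equation}

\begin{lemma}\label{sub}
In $|\eta|<\pi$, the odd part of $h-h_0(y;\cdot)$ is harmonic, and $(w_y)_+$ and $(w_y)_-$ are subharmonic distributions.
\end{lemma}

\begin{proof}
By \eqref{mono}, $w_y\equiv0$ for at most one $y$, and that case follows from the others by continuity. Let $a=x/\e$ and $b=y/\e$, and let $\mathcal P(z)$ be transport from time $0$ to time $t/\e$. The operator
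\[
\mathcal M(z)=\sqrt{F_a'}\ \mathcal P(z)\,(K_-(z)-K_+(z))\,\sqrt{F_b'}
\]
on $L^2$ is holomorphic in the whole strip $|\eta|<\pi$. So $\e\log\|\mathcal M\|$ is subharmonic there.

Off $\R$ we have $K_--K_+=(R-K_+)(z)-(R-K_+)(\bar z)^*$, which splits $\mathcal M$ into two operators of rank one. The first has norm $\|\psi(t/\e)\|_a\|\chi(0)\|_b$. The second has norm $\|\chi(t/\e)\|_a\|\psi(0)\|_b$, with $\bar z$ in place of $z$. Since $V\le C\e^{-1/2}$, \eqref{flux} and \eqref{point} give $c(z)\e I\le\|\psi\|_a^2\le2\pi I$, and likewise for $\chi$. Also \eqref{rank} holds at all times, because $[\psi,\chi]$ is conserved. Write $f=h-h_0(y;\cdot)$. Then $\e$ times the logarithms of the two norms tend to $f(z)+\eta(x-y)$ and $-f(\bar z)+\eta(x-y)$. These limits differ almost everywhere, so almost everywhere
\[
\e\log\|\mathcal M(z)\|-\eta(x-y)\to\max(f(z),-f(\bar z))=f^{\rm odd}+|w_y|=:H .
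\]
The left side is locally at most $C+\e\log(1/|\eta|)$, hence locally bounded above by the mean value inequality. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, $H$ is subharmonic.

The Riesz measures of $H(z)$ and $H(\bar z)$ agree on $\R$. So the Laplacian of $2f^{\rm odd}=H(z)-H(\bar z)$ does not charge $\R$, and $f^{\rm odd}$ is harmonic. Then $|w_y|$ is subharmonic and locally bounded, hence in $H^1_{\rm loc}$. Since $w_y$ is even, $w_y\in H^1_{\rm loc}$ too. For a test function $\varphi\ge0$, test $\Delta|w_y|\ge0$ against $\varphi\min(n(w_y)_\pm,1)$ and let $n\to\infty$. This gives $\Delta(w_y)_\pm\ge0$.
\end{proof}

\subsection{Characterizing the Limit}

In the next two lemmas, $\D_r$ is the disc of radius $r$ about a real point $E_0$.

\begin{lemma}\label{barrier}
Let $w$ be harmonic in $\D_{3r}\setminus\R$, with $w_+$ subharmonic in $\D_{3r}$. If $w\le m-b|\eta|$ with $0\le2m\le br$, then $w\le0$ in $\D_r$.
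\end{lemma}

\begin{proof}
For $E_1\in\D_r\cap\R$ and $s>0$, let $\varphi=s+m\re((z-E_1)^2)/r^2$. Since $\varphi>0$ on $\R$, the function $(w-\varphi)_+$ equals $(w_+-\varphi)_+$ near $\R$, and so it is subharmonic. It vanishes near the boundary of the square $|E-E_1|,|\eta|\le r$, hence also inside. Thus $w(E_1+i\eta)\le s$.
\end{proof}

\begin{lemma}\label{sign}
Let $w$ be continuous and even in $\D_1$, harmonic off $\R$, with $w_\pm$ subharmonic. If $w$ takes both signs in every $\D_r$, then $|w(z)|\le C|z-E_0|\sup|w|$ and $w(E_0+i\eta)=o(\eta)$.
\end{lemma}

\begin{proof}
Let $S_\pm(r)=\sup_{\D_r}w_\pm$, $\ m=S_+(8r)$ and $m'=m-w(E_0+ir)$. The function $m-w$ is positive and harmonic in the upper half of $\D_{8r}$. By its Poisson representation, $m-w\ge cm'|\eta|/r$ in $\D_{3r}$, and its mean over $\D_{2r}$ is at most $Cm'$. Since $w$ is positive somewhere in $\D_r$, Lemma \ref{barrier} forces $m'\le Cm$. As $w_-\le m-w$ is subharmonic, $S_-(r)\le CS_+(8r)$. The same holds with the signs exchanged.

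Let $d_\pm(s)=\iint_{\D_s}|\nabla w_\pm|^2$, and let $\Lambda(s)=s^{-4}d_+d_-$ be the functional of \cite{ACF}. By the maximum principle, $w$ takes both signs on each circle $\partial\D_s$. So $S_\pm(s)^2\le Cd_\pm(2s)$, and therefore
\begin{equation}\label{acf}
\sup_{\D_r}|w|\le Cr\Lambda(16r)^{1/4}.
\end{equation}
Let $\theta_\pm(s)$ be the angle of the longest arc of $\partial\D_s$ on which $\pm w>0$. From $d_\pm\le\int_{\partial\D_s}w_\pm\partial_sw_\pm$ and Wirtinger's inequality,
\[
s\Lambda'/\Lambda\ge2(\pi/\theta_++\pi/\theta_--2)\ge0 .
\]
Since $\Lambda(1/2)\le C\sup|w|^4$, \eqref{acf} gives the first claim. It also gives the second if $\Lambda(0^+)=0$.

Otherwise, let $\theta(s)$ be the angular distance from $E_0+is$ to the nearest zero of $w$ on $\partial\D_s$. By evenness, one of $\theta_\pm$ is at most $\pi-2\theta$. So $s\Lambda'/\Lambda\ge c\theta^2$, and $\int_0\theta^2\,ds/s<\infty$. Thus $w$ has a zero within distance $o(\eta)$ of $E_0+i\eta$. By the first claim, $\nabla w$ is bounded within distance $\eta/2$ of that point.
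\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}(a) and (b)]
By \eqref{mono} and Lemma \ref{barrier}, near any real point we have $w_{-y}\le0\le w_y$ for large $y$. Then $w_y$ and $-w_{-y}$ are subharmonic there, and their sum is continuous. Being upper semicontinuous, both are continuous. Together with Lemmas \ref{data} and \ref{sub}, this shows that $h$ has the properties in (a). By \eqref{lip}, it is jointly continuous in $(x,t,z)$.

Let $h_1,h_2$ both have those properties. Locally $\gamma\ge c|\eta|$, so Lemma \ref{barrier} shows that $h_1(E)$ and $h_2(E)$ lie in the range of $h_0(\cdot\,;E)$. If $h_1(E)>h_2(E)$, choose $y$ with $h_0(y;E)$ strictly between them. Then $h_1-h_2=(h_1-h_0)+(h_0-h_2)$ is subharmonic near $E$. So $(h_1-h_2)_+$ is subharmonic in $\Pi$. It vanishes on $\partial\Pi$, grows at most polynomially, and is bounded in sectors. By the Phragm\'en--Lindel\"of principle it is bounded, and hence zero. This proves (a). It also shows that $h^\e\to h$ without passing to a subsequence.

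Now fix $E$, and put
\[
Y=\inf\{y:w_y\ge0\text{ near }E\},\qquad Y'=\sup\{y:w_y\le0\text{ near }E\}.
\]
By \eqref{mono}, $Y'\le Y$, and at most one $y$ satisfies $w_y(E+i\eta)=o(\eta)$. So Lemma \ref{sign} gives $Y'=Y$.

Suppose that $w_Y\ge0$ near $E$ and $w_Y\not\equiv0$. Then $w_Y\ge b|\eta|$ near $E$ for some $b>0$. Lemma \ref{barrier} gives $w_y\ge0$ near $E$ for some $y<Y$, which is impossible. The other sign is excluded in the same way. Thus either $w_Y\equiv0$ or Lemma \ref{sign} applies, and in both cases
\begin{equation}\label{label}
|w_Y(z)|\le C|z-E|,\qquad w_Y(E+i\eta)=o(\eta).
\end{equation}
Finally, if $y>Y$, then $w_y\ge b|\eta|$ near $E$. By Lemma \ref{barrier}, the inequality $w_y\ge0$ persists near $E$ for nearby $(x,t)$. So $Y$ is upper semicontinuous, and likewise lower semicontinuous. It follows that $C$ in \eqref{label} is locally uniform.
\end{proof}

Call $(x,t,E)$ a \emph{band point}, a \emph{gap point} or a \emph{root} according as $E+u_0(Y)$ is positive, negative or zero. Near a band point, $h(x,t;E)=h_0(Y;E)$ does not depend on $(x,t)$, because $\gamma$ vanishes on $[0,\infty)$. Near a gap point, choose $y_1<Y<y_2$ close together. Then $w_{y_2}$ is subharmonic, $w_{y_1}$ is superharmonic, and their difference is harmonic. So $h-h_0(y_2;\cdot)$ is harmonic across $\R$ there.

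\subsection{Counting the Bands}

\begin{proof}[Proof of Theorem \ref{spec}(c)]
Fix $t$. For each $x$ the roots form a compact set. If it is infinite, there are roots $E_n\to E_*$ with $E_n\ne E_*$. Their labels $y_n=Y(x,t,E_n)$ tend to $y_*$, where $u_0(y_*)=-E_*$.

\smallskip\noindent\textit{Case 1: $u_0'(y_*)=u_0''(y_*)=0$.} Let $r_n>0$ be the maximum of $|u_0-u_0(y_*)|$ between $y_*$ and $y_n$. Then $r_n=o(|y_n-y_*|^2)$. At $z=E_*+ir_n$, \eqref{label} gives $|w_{y_n}-w_{y_*}|\le Cr_n$. But
\[
|w_{y_n}-w_{y_*}|=\Big|\int_{y_*}^{y_n}\gamma^{\rm e}(z+u_0(s))\,ds\Big|\ge c|y_n-y_*|\sqrt{r_n}.
\]
So this case does not occur.

\smallskip\noindent\textit{Case 2: $u_0'(y_*)=0\ne u_0''(y_*)$.} There are countably many such $y_*$. By \eqref{mono} and \eqref{label}, each occurs for at most one $x$.

\smallskip\noindent\textit{Case 3: $u_0'(y_*)\neq0$.} We treat $u_0'(y_*)>0$. For the other sign, use $-w_{y_1}$ in place of $w_{y_2}$ below. By a countable covering, we may work in a small rectangle of points $(x,E)$ on which $y_1<Y<y_2$ and $u_0(y_1)<-E<u_0(y_2)$, where $u_0'>0$ on $[y_1,y_2]$. Constants below are uniform on a smaller rectangle.

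Let $b(E)=u_0^{-1}(-E)\in(y_1,y_2)$ be the turning point. The function $n(s)=\partial_\eta\gamma^{\rm e}(s+i0)$ vanishes for $s<0$, and for $s>0$ it is $s^{-1/2}$ times a smooth function. So
\[
\rho(E):=\int_{b(E)}^{y_2}n(E+u_0(y))\,dy=\int_0^{E+u_0(y_2)}n(s)\,(u_0^{-1})'(s-E)\,ds
\]
is of class $C^3$.

Let $w=w_{y_2}\ge0$. It is subharmonic and $w_{y_1}$ is superharmonic, so $\Delta w=2\sigma(E)\,dE$ with $0\le\sigma\le\rho$. Where $Y<b$ we are at a gap point, and $\sigma=\rho$. Where $Y\ge b$ we have $w(E)=0$. At a root, \eqref{label} and the bound $\gamma^{\rm e}(s+i\eta)\le C\eta/\sqrt s$ also give $w(E+i\eta)/\eta\to\rho(E)$.

For $\eta>0$, define
\[
G=w_E-iw_\eta+i\big(\rho+i\eta\rho'-\tfrac12\eta^2\rho''\big).
\]
Up to a function holomorphic across $\R$, $w_E-iw_\eta$ is the Cauchy integral of a bounded density. Hence $G=O(\log(1/\eta))$ and $\bar\partial G=O(\eta^2)$, and $G$ has the $L^2_{\rm loc}$ boundary value $w'+i(\rho-\sigma)$. Almost everywhere, this value is either real or imaginary. So $G^2$ extends by Schwarz reflection to a function $f$ with $|\bar\partial f|\le C|\eta|^{3/2}$ in distributions. By the Cauchy--Pompeiu formula, $f$ is continuous and equals a quadratic polynomial in $z$ plus $O(|z-E_*|^{5/2})$.

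The function $f$ vanishes at every root $E$. Otherwise $G$ would be continuous up to $\R$ near $E$. Then $\re G(E)=0$ because $w\ge0=w(E)$, and $\im G(E)=0$ by the limit above, which is a contradiction. Since the roots accumulate at $E_*$, the polynomial vanishes. Thus $|G|\le C|z-E_*|^{5/4}$.

Suppose that $x<x'$ have accumulation points $E_*,E_*'$, and let $r\ge|E_*-E_*'|$ be small and positive. The function $d=w|_x-w|_{x'}\ge0$ vanishes at $E_*$. On the segment from $E_*$ to $E_*+ir$ we have $|\nabla d|=\big|G|_x-G|_{x'}\big|\le Cr^{5/4}$. By \eqref{mono}, $(x'-x)r/2\le d(E_*+ir)\le Cr^{9/4}$. Hence
\[
|x-x'|\le C|E_*-E_*'|^{5/4}.
\]
Divide the $E$-interval into $\nu$ equal parts. The set of such $x$ then has outer measure $O(\nu^{-1/4})$, so it is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}(d)]
Let $(x,t)$ have finitely many roots. By \eqref{lip}, the difference quotients of $-h$ in $x$ lie between $\eta_+$ and $\pi+\eta$. For small increments, they vanish on any given compact set of band points and are harmonic across any given compact set of gap points. So any limit differs from $\im p$ by a bounded harmonic function on $\Pi\setminus\Sigma$ that vanishes at all but finitely many boundary points. Thus
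\begin{equation}\label{hx}
h_x=-\im p\quad\text{for every $t$ and almost every $x$.}
\end{equation}
For almost every $(x,t)$, $t$ is a Lebesgue point of $\bar V(x,\cdot)$. The same argument then applies to the difference quotients in $t$, using \eqref{lip}, Lemma \ref{data} and the Phragm\'en--Lindel\"of principle. It gives $h_t=-\im q$.
\end{proof}

\section{Identifying the Oscillations}\label{sec4}

\subsection{Properties of the Theta-Function Solutions}

Fix a finite-gap set $\Sigma$. Take the inner ovals as $b$-cycles. As $a$-cycles, take doubled arcs joining the outer oval to the inner ones. Then $dp$ and $dq$ have zero $a$-periods, and the period matrix is $iB$. The Abel map based at $P_\infty$ satisfies $\re A_j=\omega_j/2$ and $A(\bar P)=-\overline{A(P)}$. Green's identity for $\omega_j$ and $\im p$ gives $A=iU/k+O(k^{-2})$.

For a divisor $\dv$, let $\mathcal L(\dv)$ be the space of meromorphic functions $f$ with $(f)\ge-\dv$. We use three classical facts; see \cite{Kr77} and \cite[Chapter I and Corollary 2.12]{Fay}.
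\begin{enumerate}
\item[(i)] If $\vartheta(Z)\ne0$, the zero divisor $\dv_Z$ of $\vartheta(A(P)+Z)$ is nonspecial of degree $g$, and it determines $Z$ modulo $\Z^g+iB\Z^g$. Every effective divisor $\dv$ of degree $g$ with $\mathcal L(\dv-P_\infty)=0$ arises in this way.
\item[(ii)] For complex $X,T$, consider functions meromorphic off $P_\infty$ with poles bounded by $\dv_Z$. A nonzero one of the form $e^{ikX+ik^2T}O(1/k)$ exists if and only if $\vartheta(Z+XU+TW)=0$. Otherwise, the only one of the form $e^{ikX+ik^2T}(1+O(1/k))$ is the Baker--Akhiezer function
\[
\Phi_Z=e^{iXp+iTq}\,\frac{\vartheta(A+Z+XU+TW)\,\vartheta(Z)}{\vartheta(A+Z)\,\vartheta(Z+XU+TW)} .
\]
\item[(iii)] With $\mathcal E$ a suitable multiple of the prime form $E(P,P_\infty)$, and $c$ a constant,
\[
\Omega_Z:=\frac{\vartheta(A+Z)\,\vartheta(A-Z)}{\vartheta(Z)^2\,\mathcal E^2}=dp+c\sum_j\partial_j(U\cdot\nabla\log\vartheta)(Z)\,dA_j .
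\]
\end{enumerate}
The first assertion of the next lemma is also classical; compare \cite[Chapter VI]{Fay}.

\begin{lemma}\label{theta}
Let $Z=Z_0+\frac i2Bn$, with $Z_0\in\R^g$, $n\in\{0,1\}^g$ and $\vartheta(Z)\neq0$. Then $\Omega_Z/dp\ge0$ on the outer oval, and $(-1)^{n_j}\Omega_Z/dp\ge0$ on the $j$th inner oval.

For real $Z$, we have $\vartheta(Z+isU)\ne0$ when $|s|\le\frac12$. The function $v=\U_\Sigma(Z+XU+TW)$ solves \eqref{micro}, and the means in $X$ of $v$ and $v^2$ are $m_1$ and $m_2$. The function $e^{-izX}\Phi_Z(X+i/2)$ solves \eqref{scat} with this potential.
\end{lemma}

\begin{proof}
Let $\vartheta_n$ be the series \eqref{wave} summed over $\Z^g+n/2$. It is even, it is real on $\R^g$, and $\vartheta_n(w+e_j)=(-1)^{n_j}\vartheta_n(w)$. On the $j$th oval $\re A=e_j/2$, so there
\[
\mathcal E^2\Omega_Z=\frac{\vartheta_n(A+Z_0)\,\vartheta_n(A-Z_0)}{\vartheta_n(Z_0)^2}=(-1)^{n_j}\frac{|\vartheta_n(A+Z_0)|^2}{\vartheta_n(Z_0)^2}.
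\]
On the outer oval the same holds without the sign. By Poisson summation, $\vartheta>0$ on $\R^g$. By (iii), the average of $\Omega_Z$ over real $Z$ is $dp$. So $\mathcal E^2dp>0$ on the ovals, which gives the first claim.

Let $Z$ be real, and suppose that $\vartheta(Z+isU)=0$ with $|s|\le\frac12$. By conjugation we may take $s>0$. By (ii), there is a function $\varphi=e^{-sk}O(1/k)$, $\varphi\ne0$, with poles bounded by $\dv_Z$. The differential
\[
e^{2sk(z-\lambda_{2g})}\,\varphi(P)\overline{\varphi(\bar P)}\,\Omega_Z
\]
is holomorphic on $\Pi\setminus\Sigma$ up to the ovals, so its boundary integral is zero. But $|\varphi|^2\Omega_Z\ge0$ along the positively oriented boundary, and there the exponential has argument in $[0,\pi)$. This is a contradiction.

Now write $\Phi_Z=e^{ikX+ik^2T}f$, where $f=1+f_1/k+\cdots$. Up to a function of $T$,
\[
f_1=im_1X+i\partial_X\log\vartheta(Z+XU+TW),
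\]
so $v=f_1(X-i/2)-f_1(X+i/2)$. The function $e^{-z}$ is real on the ovals, so it extends holomorphically to $\mathcal S\setminus\{P_\infty\}$. Near $P_\infty$ it equals $(1+k)e^{-k}$. The vanishing criterion in (ii) now gives
\[
e^{-z}\Phi_Z(X-i/2)+(i\partial_X-1-v(X))\Phi_Z(X+i/2)=0,\qquad i\partial_T\Phi_Z=\Phi_Z''-2if_1'\Phi_Z .
\]
The first equation is \eqref{scat}. The function $Q=-2if_1'(X+i/2)$ equals $2D(e^D-1)^{-1}v$. So the computation \eqref{lax} shows that $v$ solves \eqref{micro}.

Finally, let $\sigma=\log f(X-i/2)-\log f(X+i/2)=\sigma_1/k+\sigma_2/k^2+\cdots$. Its mean in $X$ is $p-k$. The first equation above reads $(1+k)(e^\sigma-1)+i(\log f)'(X+i/2)=v$. Thus $\sigma_1=v$ and $\sigma_2+\frac12v^2+v+if_1'(X+i/2)=0$. Take means and compare with \eqref{pq}.
\end{proof}

\subsection{Local Limits Are Reflectionless}

Let $t_\e\to t$, and let $\mathcal H=L^2(dX/(1+X^2))$. For $x\in\R$, put $v^\e_x(X)=u^\e(x+\e X,t_\e)$, and consider the triple $(V(0),v,\Gamma)$ of this potential. We use weak convergence in $\mathcal H$ for $v$, and locally uniform convergence for $\Gamma$. By Lemma \ref{kernel}, triples with bounded $V(0)$ have compact metrizable closure. Their limits, which we call \emph{limit triples}, retain \eqref{Gbound} and the conclusions of Lemma \ref{kernel}.

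Since $\int(V^\e)^2dx$ is bounded, a subsequence generates a Young measure \cite{Ba}. This is a family of probability measures on limit triples, indexed by $x$, with expectations $\mathbb E_x$. Translating $X$ moves $x$ by only $O(\e)$, so the law of $v$ is translation invariant for almost every $x$.

\begin{lemma}\label{refl}
For almost every $x$, the following hold almost surely with $\Sigma=\Sigma(x,t)$.
\begin{enumerate}
\item[(1)] The jump of $\Gamma$ gives no mass to the complement of the interior of $\Sigma$.
\item[(2)] On the interior of $\Sigma$, $\Gamma(E\pm i0)=\Gamma^*(E\pm i0)$ in distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{green2} to $\partial_z\psi$ and $\chi$. Since $(L-z)\partial_z\psi=\psi$, we get
\[
d(a)=\Gamma(a,a;z)=1+\langle\psi,\chi\rangle_a=1-i\partial_a[\partial_z\psi,\chi]_a .
\]
By \eqref{harm}, on a disc in $\Pi\setminus\R$ there is a holomorphic $f_a$ with $\re f_a=\frac12\log I(a)+O(1)$. Cauchy's estimate for $e^{-f_a}\psi$, with \eqref{flux} and \eqref{rank}, gives $[\partial_z\psi,\chi]_a=f_a'+O(1)$. Thus, by \eqref{hx} and \eqref{rank}, as bounded functions of $x$,
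\begin{equation}\label{means}
d(x/\e)\rightharpoonup-2i\partial_zh_x=p'(z),\qquad N(x/\e)\rightharpoonup\bar N:=\frac{\im p}\eta\quad(\eta>0).
\end{equation}
So $\mathbb E_x\Gamma(X,X;z)=p'(z)$. The jump of $p'$ is absolutely continuous and supported in $\Sigma$. By \eqref{Gbound}, expectation commutes with taking jumps. The positivity in Lemma \ref{kernel} then gives (1) for rational $X,X'$.

By \eqref{kotani}, \eqref{means} and Cauchy--Schwarz,
\[
\mathbb E_x\frac{|\Gamma-\Gamma^*|(X,X';z)}{1+V(0)}\le C\Big(\sqrt{\bar N(\bar N-\re p')}+\eta\bar N\Big).
\]
On compact parts of the open bands, $\im p$ vanishes and is smooth from above, and $\re p'=\partial_\eta\im p$. So the right side tends to zero uniformly there as $\eta\to0^+$. By Fatou's lemma, almost surely $\Gamma-\Gamma^*\to0$ in $L^1_{\rm loc}(dE)$ along some sequence $\eta\to0^+$. This gives (2) on the upper side for rational $X,X'$. The lower side follows because the jump is Hermitian.

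Both statements extend to all $X,X'$ by the derivative bounds of Lemma \ref{kernel}.
\end{proof}

\subsection{Classifying the Local Limits}

\begin{theorem}\label{rigid}
If a limit triple satisfies (1) and (2) for a finite-gap set $\Sigma$, then $v(X)=\U_\Sigma(Z+XU)$ for some $Z\in\R^g$.
\end{theorem}

\begin{proof}
\textit{Step 1: continuation.} By (1), $\Gamma$ is holomorphic across the gaps. By (2) and Lemma \ref{kernel}, the rule $\Gamma(\bar P)=\Gamma^*(P)$ continues it holomorphically to $\mathcal S$, except possibly at the band edges, $P_0$ and $P_\infty$. At those points we use a standard fact: a function holomorphic in $\D_r$ and bounded by $1/|\eta|$ is bounded by $C/r$ in $\D_{r/2}$.

At an edge this gives $\Gamma=O(|z-\lambda_j|^{-1})$. A term $c/(z-\lambda_j)$ would produce an atom in the jump, which (1) excludes. So $\Gamma\,dz$ is holomorphic there. Along the unbounded band, the same fact and \eqref{Gbound} show that $\Gamma$ is bounded near $P_0$ and that $e^{-ik(X-X')}\Gamma$ is bounded near $P_\infty$. Both are therefore holomorphic, and the latter equals $1$ at $P_\infty$. Applying the fact to difference quotients in $X$, and then the maximum principle, shows that these continuations are smooth in $X$.

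Let $\varphi$ be a translate of a Gaussian. Before the limit,
\[
\int\Phi\,\varphi\,dX=e^{-z/2}\int e^{izX}\psi(X)\varphi(X+i/2)\,dX .
\]
By \eqref{flux} and \eqref{rank}, it follows that $\int\Gamma(X,X';z)\varphi(X)\,dX=O(e^{-E/2})$ on the line $\eta=-\pi/2$, uniformly in the potential. Hence $\Gamma$ vanishes at $P_0$, and $\Gamma\,dz$ is holomorphic on $\mathcal S\setminus\{P_\infty\}$.

\smallskip\noindent\textit{Step 2: the divisor.} The differential $\Omega=\Gamma(0,0)\,dz$ has $2g$ zeros, since its only pole is $\Omega\sim dk$ at $P_\infty$. Put $\Phi(X,P)=\Gamma(X,0;P)/\Gamma(0,0;P)$. Since $\Gamma$ has rank one,
\[
\Gamma(X,X';P)\,dz=\Phi(X,P)\,\overline{\Phi(X',\bar P)}\ \Omega .
\]
Let $\dv$ be the least effective divisor on $\mathcal S\setminus\{P_\infty\}$ that bounds the poles of every $\Phi(X,\cdot)$. As $X$ and $X'$ are independent, $\Omega$ vanishes on $\dv+\bar\dv$. So $\deg\dv\le g$.

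The function $\partial_X^j\Phi(0,\cdot)$ lies in $\mathcal L(\dv+jP_\infty)$ and behaves like $(ik)^j$ at $P_\infty$. For large $\nu$, the Riemann--Roch theorem then gives
\[
\nu+1+\dim\mathcal L(\dv-P_\infty)\le\dim\mathcal L(\dv+\nu P_\infty)=\deg\dv+\nu+1-g .
\]
Hence $\deg\dv=g$ and $\mathcal L(\dv-P_\infty)=0$. By (i), $\dv=\dv_Z$ for some complex $Z$.

\smallskip\noindent\textit{Step 3: reality.} The holomorphic differential $\Omega-\Omega_Z$ vanishes on the nonspecial divisor $\dv$, so $\Omega=\Omega_Z$. Comparing zeros gives $\bar\dv=\dv_{-Z}$. On the other hand, $\overline{\vartheta(A(\bar P)+Z)}=\vartheta(A(P)-\bar Z)$, so $\bar\dv=\dv_{-\bar Z}$. Thus $Z\equiv\bar Z$, and we may take $Z=Z_0+\frac i2Bn$ as in Lemma \ref{theta}. On the upper side of each band, $p'>0$, and $\Gamma(0,0)\ge\frac12$ by Lemma \ref{defect}. So $\Omega/dp>0$ there, and $n=0$. By (ii), $\Phi=\Phi_Z$ at $T=0$.

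\smallskip\noindent\textit{Step 4: the potential.} Let $v_\nu$ be potentials whose triples converge to the given one. Fix $z\notin\dv$ with $\eta>0$, and normalize the right solutions by $\psi_\nu^\circ(0)=1$. Then $\|\psi_\nu\|_0\le1$, and we may assume that $\psi_\nu\rightharpoonup\psi$ in $L^2(F_0'\,dX)$.

Let $f_\nu=e^{-\pi X^2}\psi_\nu$. Multiply \eqref{scat} by $e^{-\pi X^2}$ and take Fourier transforms. This shows that
\[
\hat f_\nu(\xi)\qquad\text{and}\qquad e^{\pi+\xi}\hat f_\nu(\xi+2\pi)-\xi\hat f_\nu(\xi)
\]
are bounded uniformly in $\nu$ and $\xi$. So $\hat f_\nu$ is uniformly $O(1/|\xi|)$ at $-\infty$ and $O(\xi e^{-\xi})$ at $+\infty$. By dominated convergence, $f_\nu$ and $f_\nu^\circ$ converge strongly in $L^2$. Hence $\psi$ solves \eqref{scat} with potential $v$ when tested against narrow Gaussians, and $\psi^\circ=e^{-izX}\Phi_Z$. Thus $\psi$ is a nonzero multiple of $e^{-izX}\Phi_Z(X+i/2)$. By Lemma \ref{theta}, this real-analytic function also solves \eqref{scat} with potential $\U_\Sigma(Z+XU)$. The two potentials therefore agree almost everywhere.
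\end{proof}

\subsection{Strong Convergence}

As in \cite{LL,Mi}, we upgrade weak convergence by showing that no $L^2$ norm is lost.

\begin{lemma}\label{mass}
For every $t$, $\int m_2(x,t)\,dx=\|u_0\|_{L^2}^2$.
\end{lemma}

\begin{proof}
Let $H=h(x,t;\cdot)-h_0(x;\cdot)+t\im k^2$. Since $u_0$ is bounded, $H$ vanishes far along the positive axis and is harmonic across the far negative axis. By reflection, it is a harmonic function of $k$ on a region $|k|>R$ independent of $x$. It grows at most polynomially and is bounded in sectors. So $H=-\im(c_1/k+c_2/k^2+\cdots)$ with real, Lipschitz coefficients $c_j(x)$. From \eqref{hx} and
\[
k(z+c)=k+c+\frac ck-\frac{c^2}{2k^2}+O(k^{-3}),
\]
we get $2c_2'=u_0^2-m_2$.

By \eqref{lip}, $H$ is locally bounded in $k$, uniformly in $x$. By Lemma \ref{data}, its average over any $x$-interval of length $r$ is $O(r^{-1/2})$ in a sector. By a normal family argument, the corresponding averages of $c_2$ tend to zero as $r\to\infty$. Now integrate $c_2'$ against the piecewise linear cutoff that equals $1$ on $[-r,r]$ and $0$ outside $[-2r,2r]$. Since $m_2\ge0$, monotone convergence finishes the proof.
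\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbb T_x\subset\mathcal H$ be the compact set of profiles $\U_{\Sigma(x,t)}(Z+XU)$, $Z\in\R^g$. It depends measurably on $x$. By Lemma \ref{refl} and Theorem \ref{rigid}, $v\in\mathbb T_x$ almost surely. Translation invariance and Lemma \ref{theta} give $\mathbb E_x\|v\|_{\mathcal H}^2=\pi m_2$. Write
\[
\dist(v,\mathbb T_x)^2=\|v\|_{\mathcal H}^2-s(x,v),\qquad s(x,v)=\max_{f\in\mathbb T_x}\big(2(v,f)_{\mathcal H}-\|f\|_{\mathcal H}^2\big).
\]
The function $s(x,\cdot)$ is weakly continuous on bounded sets. Averaging over $Z$ gives $s\ge2m_1(v,1)_{\mathcal H}-\pi m_2$. Since $m_1^2\le m_2\in L^1$, the negative parts of $s(x,v_x^\e)$ are uniformly integrable and tight. By the lower semicontinuity theorem for Young measures \cite{Ba} and Lemma \ref{mass},
\[
\liminf\int s(x,v^\e_x)\,dx\ge\int\mathbb E_x\|v\|_{\mathcal H}^2\,dx=\pi\|u_0\|_{L^2}^2=\lim\int\|v_x^\e\|_{\mathcal H}^2\,dx .
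\]
The subsequence was arbitrary. So for every choice of $t_\e\to t$,
\begin{equation}\label{space}
\int\dist(v_x^\e,\mathbb T_x)^2\,dx\to0,\qquad \|v_x^\e\|_{\mathcal H}^2\rightharpoonup\pi m_2\ \text{ in }L^1(dx).
\end{equation}
The second statement follows by applying lower semicontinuity on a measurable set and on its complement.

It remains to identify the dependence on $T$. Put $v_x^\e(X,T)=u^\e(x+\e X,t+\e T)$. Apply \eqref{space} with $t_\e=t+\e T$ and integrate over $|T|\le\ell$. Every sequence $\e\to0$ then has a subsequence along which, for almost every $x$,
\[
\int_{-\ell}^{\ell}\dist(v_x^\e(\cdot,T),\mathbb T_x)^2\,dT\to0 .
\]
Fix such an $x$. Then $\|v_x^\e(\cdot,T)\|_{\mathcal H}^2$ is uniformly integrable in $T$. By \eqref{micro}, $\int v_x^\e\varphi\,dX$ is equicontinuous in $T$ for each Schwartz function $\varphi$. As $\mathbb T_x$ is compact, the sequence $v^\e_x$ is precompact in $L^2([-\ell,\ell];\mathcal H)$. Each limit $v$ is a solution of \eqref{micro} with values in $\mathbb T_x$.

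Such a solution is almost periodic in $X$, and all its derivatives are bounded. Let $\tilde v=\U_\Sigma(Z+XU+TW)$ have the same initial value. Since $M\partial_X$ is skew-symmetric, the mean $\mu(T)$ in $X$ of $(v-\tilde v)^2$ satisfies $|\mu'|\le C\mu$. So $v=\tilde v$.

Thus the $x$-integrand in \eqref{mainlim} tends to zero almost everywhere along the subsequence. It is at most
\[
C\int_{-\ell}^\ell\|v_x^\e(\cdot,T)\|_{\mathcal H}^2\,dT+Cm_2,
\]
which is uniformly integrable and tight by \eqref{space}. Vitali's theorem gives \eqref{mainlim}.
\end{proof}

\section{Conclusion}

Theorems \ref{spec} and \ref{main} justify Whitham's description of the ILW dispersive shock wave for general initial conditions and all times. They determine its genus, waveform, wavenumbers and frequencies almost everywhere.

Three questions remain. The first is to find the phase $Z$ and a rate of convergence when $u^\e(\cdot,0)=u_0$ exactly. This needs finer information than the exponent $h$, of the kind contained in the conjecture of \cite{Mi} on the semiclassical scattering data. Our argument neither uses nor proves that conjecture. The second is to describe the transition layers at the points where the genus changes, which an $L^2$ statement does not see. The third is whether, for analytic $u_0$, the genus is finite at every point.

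\end{document}
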